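\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\calC}{\mathcal C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The $c$-theorem for the $tt^\ast$ equations]{The $c$-theorem and the globally smooth solutions of the $tt^\ast$ equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{intro}

A solution of the $tt^\ast$ equations carries a Hermitian matrix $Q$ which varies with the length scale of the underlying field theory. At a conformal point its eigenvalues are the charges of the ground states, and the difference of the two extreme eigenvalues is the central charge $\hat c$. S. Cecotti and C. Vafa proposed to use this difference at every scale, as an ``algebraic $c$-function'' (see \cite{CV91}, and also \cite{CFIV}, \cite{DV}). To deserve the name, it should decrease along the renormalization group flow. We shall prove that it does, in every rank, for every solution which is smooth at all large scales. More generally, the sum of the $k$ largest eigenvalues of $Q$ is non-increasing for each $k$. Neither a mass gap nor an asymptotic condition is assumed.

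We then use this to decide which massive solutions are smooth on the whole space of couplings. Massive solutions are labelled by real Stokes matrices $S$ (\cite{Du}, \cite{CV93}), and the answer is that $S+S^T$ must be positive semidefinite. For any other $S$, a generic trajectory meets a singularity at a finite scale.

The $c$-theorem of A. Zamolodchikov (\cite{Za}) concerns a different function, built from correlators of the stress tensor, which are not part of the $tt^\ast$ data. The general results on $Q$ known to us are asymptotic. C. Hertling (\cite{He}) placed $Q$ in a Hodge-theoretic setting, and C. Sabbah (\cite{Sa10}) and T. Mochizuki (\cite{Mo}) computed its limits at the two ends of the flow; see the survey \cite{Sa11}. In rank two, monotonicity can be read off from the sinh-Gordon equation. We know of no earlier proof in general.

As for smoothness, the sufficiency of a positivity condition on $S+S^T$ was conjectured by Hertling and C. Sevenheck (\cite{HSe}) and proved by Hertling and Sabbah (\cite{HSa}). Our contribution is its necessity, although the method gives a short proof of sufficiency too. Necessity is expected physically, because a theory with $\hat c>1$ has irrelevant couplings (cf.\ \cite{CV93}). In rank two it is known from the third Painlev\'e equation (\cite{MTW}, \cite{GH}). In higher rank it cannot be detected on a single trajectory, as the $tt^\ast$-Toda equations show (\cite{GIL}; see also \cite{Gu}).

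We take the loop group interpretation in section \ref{flow} from the study of $\C P^1$ by J. Dorfmeister, M. Guest and W. Rossman (\cite{DGR}). They interpret global smoothness as the condition that a holomorphic frame stays in one Iwasawa orbit of a loop group, use homogeneity to turn this into an ordinary differential equation, and control the limit point by a nilpotent model. To reach all scales they need Painlev\'e theory. Here we use a convexity property of the differential equation, which holds in all ranks. It shows that the frame stays in its orbit at all larger scales if and only if the $c$-function is non-increasing.

\section{The renormalization group flow}\label{flow}

This section sets up the equations and their loop group interpretation. We write $X^\dagger$ for the adjoint of a matrix, $X^T$ for its transpose, $\Vert X\Vert$ for its operator norm, and $\vert X\vert^2=\tr XX^\dagger$.

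\medskip
\noindent{\em The $tt^\ast$ equations}

Consider a holomorphic Hermitian bundle of rank $n\ge2$ on a complex manifold $M$, with Chern connection $D$. A $tt^\ast$ structure consists of an endomorphism-valued $(1,0)$-form $C$ and endomorphisms $U$ and $Q=Q^\dagger$ such that
\[
\nabla=D+\tfrac1\la C+\la C^\dagger+
\left(\tfrac1\la U-Q-\la U^\dagger\right)\tfrac{d\la}{\la}
\]
is flat on $M\times\C^\ast$ (see \cite{He}). It is called real if there is a $D$-parallel real form, in whose orthonormal frames $C,U$ are symmetric and $Q$ is antisymmetric. On a holomorphic disk where $C=\varphi\,d\zeta$, flatness gives
\begin{equation}\label{hitchin}
D_{\bar\zeta}\varphi=0,\qquad [D_\zeta,D_{\bar\zeta}]=-[\varphi,\varphi^\dagger].
\end{equation}

An Euler field is a holomorphic vector field $E$ with $C(E)=-U$. The renormalization group flow is the flow of $E+\bar E$, and its time $t$ is the logarithm of the length scale. In a parallel unitary frame along a trajectory we have $\nabla=d-K\,dt+A\,d\la/\la$, where
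\begin{equation}\label{KA}
K=\tfrac1\la U+\la U^\dagger,\qquad A=\tfrac1\la U-Q-\la U^\dagger .
\end{equation}
Flatness says that $\dot A=-\la\partial_\la K+[K,A]$, that is,
\begin{equation}\label{ode}
\dot U=U+[Q,U],\qquad \dot Q=2[U,U^\dagger].
\end{equation}
We denote the maximal interval of a solution by $(t_-,t_+)$. Note that $\tr Q$ is constant. If either $U$ or $Q$ is bounded on a finite interval, then (\ref{ode}) shows that the other is too. Hence {\em both $U$ and $Q$ are unbounded near a finite endpoint.}

\medskip
\noindent{\em The Iwasawa factorization}

Let $\La$ be the group of holomorphic maps $\C^\ast\to GL_n\C$, and $\La_+$ the subgroup of those which extend to holomorphic maps $\C\to GL_n\C$. Put $X^\ast(\la)=X(-1/\bar\la)^\dagger$, so that $K^\ast=-K$ and $A^\ast=A$, and let $\La_\R=\{F\in\La\mid F^\ast F=I\}$. This real form plays the role of the twisted loop group of $SU_{1,1}$ in \cite{DGR}. By Liouville's theorem, $\La_\R\cap\La_+$ consists of the constant unitary matrices.

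Given initial data $(U_0,Q_0)$, define $A_0$ by (\ref{KA}), and let $\Psi$ be a multi-valued solution of $\Psi^{-1}\la\partial_\la\Psi=A_0$. Homogeneity means that a change of scale acts on the holomorphic data by rescaling $\la$. It is therefore described by the single-valued frame
\[
L(t,\la)=\Psi(\la)^{-1}\Psi(e^{-t}\la).
\]
The rescaled data are pure and polarized, in the sense of \cite{HSe}, exactly when $L(t)$ has an Iwasawa factorization $L(t)\in\La_\R\La_+$ (cf.\ \cite{DGR}, \cite{Ir}).

\begin{proposition}\label{iwasawa}
The interval $(t_-,t_+)$ is the connected component of $0$ in $\{t\in\R\mid L(t)\in\La_\R\La_+\}$.
\end{proposition}

\begin{proof}
On $(t_-,t_+)$ define $F$ by $F^{-1}\dot F=-K$, $F(0)=I$. It takes values in $\La_\R$. Put $\Phi=\Psi F$. Both $A$ and $\Phi^{-1}\la\partial_\la\Phi$ solve $\dot X=-\la\partial_\la K+[K,X]$ with $X(0)=A_0$, so they are equal. Let $B=F^{-1}L$. Then $G(t,\mu)=B(t,e^t\mu)=\Phi(t,e^t\mu)^{-1}\Psi(\mu)$ satisfies
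\[
\dot G=(K-A)(t,e^t\mu)\,G=(Q+2e^t\mu U^\dagger)\,G,\qquad G(0,\mu)=I.
\]
The coefficient is entire in $\mu$, so $B(t)\in\La_+$.

Conversely, suppose that $L(t_1)=F_1B_1$, and put
\[
\Psi_1=\Psi F_1=\Psi(e^{-t_1}\la)B_1^{-1},\qquad A_1=\Psi_1^{-1}\la\partial_\la\Psi_1 .
\]
The first expression for $\Psi_1$ gives $A_1^\ast=A_1$. The second shows that $A_1$ has at most a simple pole at $0$. Thus $A_1$ has the form (\ref{KA}) for a pair $(U_1,Q_1)$, which is determined by $t_1$ up to unitary conjugation. For small $\tau$, the local solution with this initial value gives $\Psi_1(e^{-\tau}\la)=\Psi_1(\la)F_2B_2$, and hence the factorization $L(t_1+\tau)=(F_1F_2)(B_2B_1(e^{-\tau}\la))$. The pairs attached to times near $t_1$ are therefore unitarily conjugate to values of this local solution, and so are bounded. Hence $t_1\ne t_\pm$.
\end{proof}

\medskip
\noindent{\em Two estimates}

We need two standard inequalities. The first is due to P. Henrici (\cite{Hen}), and the second is of Ahlfors--Keller--Osserman type. Their combined use goes back to the main estimate of C. Simpson (\cite{Si}). Put $\kappa=(n^3-n)/12$. For a matrix $X$ with eigenvalues $x_j$, put $\Delta(X)=\vert X\vert^2-\sum\vert x_j\vert^2$.

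\begin{lemma}\label{estimates}
(a) $\Delta(X)\ge0$, and $\Delta(X)^2\le\kappa\,\vert[X,X^\dagger]\vert^2$.

\noindent(b) Let $w$ be a smooth real function on $\vert\zeta\vert<R$ such that $w_{\zeta\bar\zeta}\ge w^2/\kappa$ wherever $w>0$. Then $w(0)\le 6\kappa/R^2$.
\end{lemma}

\begin{proof}
(a) After a unitary conjugation $X$ is upper triangular, and then $\Delta(X)=\sum_{i<j}\vert X_{ij}\vert^2$. Let $H=\diag(\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2)$. We have $\vert H\vert^2=\kappa$ and $\tr H[X,X^\dagger]=\sum_{i<j}(j-i)\vert X_{ij}\vert^2\ge\Delta(X)$. Now apply the Cauchy--Schwarz inequality.

(b) Shrinking $R$ slightly, we may assume that $w$ is bounded. The function $\psi=6\kappa R^2(R^2-\vert\zeta\vert^2)^{-2}$ satisfies $\psi_{\zeta\bar\zeta}\le\psi^2/\kappa$ and tends to $\infty$ at the boundary. At a positive maximum of $w-\psi$ we would have $(w-\psi)_{\zeta\bar\zeta}\ge(w^2-\psi^2)/\kappa>0$, which is impossible. Hence $w\le\psi$.
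\end{proof}

\section{The $c$-function and the Stokes matrix}\label{data}

Let $q_1\ge\dots\ge q_n$ be the eigenvalues of $Q$, and put
\[
\si_k=q_1+\dots+q_k,\qquad c=q_1-q_n=\si_1+\si_{n-1}-\tr Q .
\]
This $c$ is the $c$-function. For a real structure the eigenvalues are symmetric about $0$, so $c=2\Vert Q\Vert$.

We call a solution of (\ref{ode}) irreducible if no proper nonzero subspace is invariant under $U$, $U^\dagger$ and $Q$. By uniqueness of solutions, this condition is independent of $t$, and every solution is an orthogonal sum of irreducible ones. On a summand of rank one, $Q$ is constant.

On the circle $\la=e^{i\theta}$, the flat sections $a(t,\theta)$ of $\nabla$ satisfy
\begin{equation}\label{flat}
\partial_ta=(e^{-i\theta}U+e^{i\theta}U^\dagger)a,\qquad
\partial_\theta a=i(Q-e^{-i\theta}U+e^{i\theta}U^\dagger)a .
\end{equation}
Here $\theta$ ranges over $\R$. Differentiation shows that the Seifert form
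\[
\chi(a,b)=a(t,\theta)^\dagger\, b(t,\theta+\pi)
\]
is independent of $t$ and $\theta$. If $(\mathcal Mb)(t,\theta)=b(t,\theta+2\pi)$ is the monodromy, then
\begin{equation}\label{herm}
\chi(a,b)+\overline{\chi(b,a)}=\chi(a,(I+\mathcal M^{-1})b).
\end{equation}

A real structure is called massive if $U$ has distinct eigenvalues $u_1,\dots,u_n$. There are then eigenvectors $e_j$ with $e_i^Te_j=\delta_{ij}$, and the spectral projections are $\Pi_j=e_je_j^T$. In a generic sector at $\la=0$ of angle slightly more than $\pi$, there are unique flat sections $a_j\sim e^{u_j/\la}e_j$. With a suitable ordering, $S_{ij}=a_i(\la)^Ta_j(e^{i\pi}\la)$ is a unipotent upper triangular matrix, the Stokes matrix.

The solutions considered by Cecotti and Vafa are those for which the $a_j$ are real on $\vert\la\vert=1$. For these, $S$ is real and
\begin{equation}\label{gram}
S_{ij}=\chi(a_i,a_j).
\end{equation}
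They are constructed from $S$ by a Riemann--Hilbert problem. Let $\calC$ be the universal cover of $\{u\in\C^n\mid u_i\ne u_j\}$, with a chosen base point and sector. We shall use the following facts from \cite{Du}; see also \cite{CV93} and section 10 of \cite{HSe}.

\smallskip
\noindent(F1) Each real unipotent upper triangular $S$ defines an isomonodromic family of data on $\calC$. The data at $e^tu$ are obtained from those at $u$ by rescaling $\la$. Changing the base point replaces $S$ by another such matrix, of the form $PSP^T$ with $P\in GL_n\R$.

\noindent(F2) The set $M_S\subseteq\calC$ where the data are pure and polarized is open. It carries a real massive $tt^\ast$ structure satisfying (\ref{gram}), with $C=-\sum\Pi_j\,du_j$ and $E=\sum u_j\,\partial/\partial u_j$. For $S=I$ this is $U=\diag(u)$, $Q=0$.

\noindent(F3) For $(u,S)$ in a compact set there is a $t_0$ such that $e^tu\in M_S$ for all $t\ge t_0$. Up to orthogonal conjugation, the pair $(U,Q)$ at $e^{t_0}u$ depends continuously on $(u,S)$. (The jumps of the Riemann--Hilbert problem tend to $I$ exponentially as $e^t\to\infty$.)

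\smallskip
Thus each ray $\{e^tu\mid t\in\R\}$ gives a solution of (\ref{ode}) with $t_+=\infty$. By Proposition \ref{iwasawa}, the whole ray lies in $M_S$ if and only if $t_-=-\infty$.

Our results are Theorem \ref{ctheorem}, on the monotonicity of $c$, and Theorem \ref{global}, which determines when $M_S=\calC$. The argument runs as follows.

\noindent{\em First step:} Differentiating (\ref{ode}) once more shows that $\si_k$ is a convex function of $e^{2t}$ (Proposition \ref{convex}). If $t_+=\infty$ then $Q$ is bounded at $+\infty$ (Lemma \ref{bounded}), and monotonicity follows.

\noindent{\em Second step:} A solution on all of $\R$ is close to a nilpotent model as $t\to-\infty$ (Lemma \ref{model}). If the neighbouring rays are smooth as well, the limit of $Q$ has norm at most $\frac12$ (Lemma \ref{half}). The first step extends this bound to every scale, and that forces $\re\chi\ge0$ (Proposition \ref{positive}).

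\section{First step: The $c$-theorem}\label{first}

\begin{theorem}\label{ctheorem}
Let $(U,Q)$ be any solution of (\ref{ode}), and let $0<k<n$.

\noindent(a) If $t_+=\infty$, then $\si_k$ and $c$ are non-increasing on $(t_-,\infty)$. They are strictly decreasing if the solution is irreducible.

\noindent(b) If $t_+<\infty$, then $c\to\infty$ as $t\to t_+$.
\end{theorem}

We begin with a property of all solutions, global or not.

\begin{proposition}\label{convex}
For $0<k<n$, $\si_k$ is a convex function of $s=e^{2t}$. It is strictly convex if the solution is irreducible.
\end{proposition}

\begin{proof}
Write a prime for $d/ds$, so that $4s^2Q''=\ddot Q-2\dot Q$. By (\ref{ode}) we have $\dot U^\dagger=U^\dagger+[U^\dagger,Q]$, and therefore
\begin{equation}\label{second}
2s^2Q''=[U^\dagger,[U,Q]]+[U,[U^\dagger,Q]].
\end{equation}
Fix $s_0$, and take any orthonormal basis in which $Q(s_0)=\diag(q_1,\dots,q_n)$. At $s_0$, each of the two terms on the right of (\ref{second}) has $(i,i)$ entry
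\[
\sum_j(q_i-q_j)\left(\vert U_{ij}\vert^2+\vert U_{ji}\vert^2\right).
\]
Put $\phi(s)=\sum_{i\le k}Q_{ii}(s)$ in this fixed basis. When we sum over $i\le k$, the terms with $j\le k$ cancel, leaving
\begin{equation}\label{key}
s_0^2\,\phi''(s_0)=\sum_{i\le k<j}(q_i-q_j)\left(\vert U_{ij}\vert^2+\vert U_{ji}\vert^2\right)\ \ge\ 0 .
\end{equation}
By Ky Fan's maximum principle, $\phi\le\si_k$ everywhere, with equality at $s_0$.

If the continuous function $\si_k$ were not convex, then for some affine function $\ell$ and some $\eps>0$ the function $\si_k+\eps s^2-\ell$ would have a local maximum at some $s_0$. The same would hold for $\phi+\eps s^2-\ell$, contrary to (\ref{key}). This proves convexity.

Now suppose that the solution is irreducible and that $\si_k$ is affine on an open interval. At each $s_0$ in this interval $\phi''(s_0)\le0$. So every term in (\ref{key}) vanishes, for every choice of ordered eigenbasis.

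If $q_k>q_{k+1}$, the first $k$ basis vectors then span a subspace invariant under $U,U^\dagger,Q$, which is excluded. Thus $q_k=q_{k+1}$. Any unit vector in the corresponding eigenspace may be taken as either the $k$-th or the $(k+1)$-th basis vector. It follows that $U$ and $U^\dagger$ have no entries between this eigenspace and the others. By irreducibility $Q(s_0)$ is scalar.

Since $\tr Q$ is constant, $Q$ is constant on the interval, so $[U,U^\dagger]=0$. An eigenvector of the normal matrix $U$ now spans an invariant line, which is a contradiction.
\end{proof}

\begin{lemma}\label{bounded}
The eigenvalues $v_j$ of $V=e^{-t}U$ are constant. Put $m=\sum\vert v_j\vert^2$.

\noindent(a) If $t_+=\infty$, then $\tr Q^2$ is non-increasing.

\noindent(b) If the solution is defined on $(t_1-R,t_1+R)$, then
\[
\vert U(t_1)\vert^2\le m\,e^{2(t_1+R)}+6\kappa/R^2 .
\]
\end{lemma}

\begin{proof}
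We have $\dot V=[Q,V]$, which gives the first assertion, and $\dot Q=2e^{2t}[V,V^\dagger]$. For $\delta=\Delta(V)=\vert V\vert^2-m$, differentiation gives
\begin{align}
\dot\delta&=2\tr Q[V,V^\dagger]=\tfrac12e^{-2t}\,\tfrac{d}{dt}\tr Q^2,\label{d1}\\
\ddot\delta&=4e^{2t}\,\vert[V,V^\dagger]\vert^2+4\,\vert[Q,V]\vert^2 .\label{d2}
\end{align}
We shall apply Lemma \ref{estimates}(b) to functions of $t=t_1+\re\zeta$, for which $w_{\zeta\bar\zeta}=\frac14\ddot w$.

(a) On $\vert t-t_1\vert<1$, the function $w=e^{2(t_1-1)}\delta$ satisfies $\frac14\ddot w\ge w^2/\kappa$, by (\ref{d2}) and Lemma \ref{estimates}(a). Hence $\delta(t_1)\le6\kappa e^{2-2t_1}$ for all large $t_1$. As $\delta$ is convex by (\ref{d2}), it must be non-increasing. Now use (\ref{d1}).

(b) From $\vert U\vert^2=e^{2t}(\delta+m)$, (\ref{d1}) and (\ref{d2}), we obtain
\[
\tfrac14\tfrac{d^2}{dt^2}\vert U\vert^2=\vert U+[Q,U]\vert^2+\vert[U,U^\dagger]\vert^2\ge\Delta(U)^2/\kappa .
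\]
On the given interval, $w=\vert U\vert^2-me^{2(t_1+R)}$ satisfies $w\le\Delta(U)$. So Lemma \ref{estimates}(b) applies to $w$.
\end{proof}

\begin{remark}
Part (a) is closely related to the positivity of the K\"ahler metric whose potential is the logarithm of the $\tau$-function (\cite{CVI}). It does not by itself make the extreme eigenvalues monotone, and we use it only as a bound.
\end{remark}

\begin{proof}[Proof of Theorem \ref{ctheorem}]
(a) By Proposition \ref{convex} and Lemma \ref{bounded}(a), $\si_k$ is a convex function of $s$ which is bounded as $s\to\infty$. Such a function is non-increasing, and it is strictly decreasing if it is strictly convex. The statements for $c=\si_1+\si_{n-1}-\tr Q$ follow.

(b) Being convex in $s$ and non-negative, $c$ has a limit in $[0,\infty]$ as $t\to t_+$. If this limit were finite, $Q$ would be bounded near $t_+$, since its trace is constant. This is impossible at a finite endpoint.
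\end{proof}

\section{Second step: The globally smooth solutions}\label{secondstep}

\begin{theorem}\label{global}
For a real unipotent upper triangular matrix $S$, the following conditions are equivalent:

\noindent(i) $M_S=\calC$;

\noindent(ii) $M_S$ contains a nonempty open set which is a union of rays;

\noindent(iii) $S+S^T$ is positive semidefinite.

\noindent If they hold, then $c\le1$ on $\calC$. If they fail, the rays contained in $M_S$ form a closed nowhere dense set. On every other ray $t_-$ is finite, and $c\to\infty$ as $t\to t_-$.
\end{theorem}

As noted in the introduction, (iii)$\Rightarrow$(i) goes back to \cite{HSa}.

We first examine the limit $t\to-\infty$. The matrix $N$ below is the counterpart of the nilpotent matrix in the model of \cite{DGR}.

\begin{lemma}\label{model}
Suppose that $t_-=-\infty$. Then there are a constant Hermitian matrix $Q_-$ and matrices $N(t)$ with $[Q_-,N]=-N$ such that, as $t\to-\infty$,
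\[
Q=Q_-+O(\vert t\vert^{-1}),\qquad U=N+O(t^{-2}),\qquad N=O(\vert t\vert^{-1}).
\]
The monodromy $\mathcal M$ has the same eigenvalues as $e^{2\pi iQ_-}$.
\end{lemma}

\begin{proof}
Lemma \ref{bounded}(b), with $R=\vert t\vert/2$, gives $U=O(\vert t\vert^{-1})$. Hence $\dot Q=O(t^{-2})$, which gives the first estimate.

Write $U=\sum U_\beta$, where $[Q_-,U_\beta]=\beta U_\beta$, and put $N=U_{-1}$. By (\ref{ode}), $\dot U_\beta=(1+\beta)U_\beta+r_\beta$ with $r_\beta=O(t^{-2})$. If $1+\beta>0$, we fix $t_1\ll0$ and write
\[
U_\beta(t)=e^{(1+\beta)(t-t_1)}U_\beta(t_1)-\int_t^{t_1}e^{(1+\beta)(t-\tau)}r_\beta(\tau)\,d\tau .
\]
If $1+\beta<0$, boundedness gives $U_\beta(t)=\int_{-\infty}^te^{(1+\beta)(t-\tau)}r_\beta(\tau)\,d\tau$. In both cases $U_\beta=O(t^{-2})$.

Finally, for each $t$, the transport from $\theta=0$ to $\theta=2\pi$ in (\ref{flat}) is conjugate to $\mathcal M$. It converges to $e^{2\pi iQ_-}$, so the characteristic polynomials agree.
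\end{proof}

\begin{lemma}\label{half}
Assume (ii). On each ray of the open set in (ii) we have $\Vert Q_-\Vert\le\frac12$.
\end{lemma}

\begin{proof}
Fix a point $u$ of the open set. There is a $\rho>0$ with the following property: for all $t$ and $j$, the disk obtained from $e^tu$ by adding $\zeta$ to its $j$-th coordinate, $\vert\zeta\vert<\rho e^t$, lies in $M_S$. On this disk $C=-\Pi_j\,d\zeta$. By (\ref{hitchin}) and Lemma \ref{estimates}(a), the function $w=\Delta(\Pi_j)=\vert\Pi_j\vert^2-1$ satisfies
\[
w_{\zeta\bar\zeta}=\vert D_\zeta\Pi_j\vert^2+\vert[\Pi_j,\Pi_j^\dagger]\vert^2\ge w^2/\kappa .
\]
So Lemma \ref{estimates}(b) gives $\vert\Pi_j\vert=O(e^{-t})$ on the ray as $t\to-\infty$.

Take a real parallel frame along the ray, and extend the eigenvectors $e_j$ from $t=0$ by $\dot e_j=Qe_j$. They remain eigenvectors because $\dot V=[Q,V]$. They still satisfy $e_i^Te_j=\delta_{ij}$ because $Q^T=-Q$. Hence $\vert e_j\vert^2=\vert e_je_j^T\vert=\vert\Pi_j\vert$. As the $e_j$ form a basis,
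\begin{equation}\label{growth}
\text{every solution of $\dot x=Qx$ satisfies $\vert x\vert^2=O(e^{-t})$ as $t\to-\infty$.}
\end{equation}

Suppose that the lowest eigenvalue $-q$ of $Q_-$ has $q>\frac12$. Choose $p\in(\frac12,q)$ so that all other eigenvalues exceed $-p$. Let $J$ be $I$ on the lowest eigenspace and $-I$ on its orthogonal complement. Then $J(Q_-+p)$ is negative definite. Hence, for some $t_1$ and all $t\le t_1$,
\[
\tfrac{d}{dt}\left(e^{2pt}x^\dagger Jx\right)=2e^{2pt}\re x^\dagger J(Q+p)x\le0 .
\]
Take for $x(t_1)$ a unit vector in the lowest eigenspace. Then $\vert x\vert^2\ge x^\dagger Jx\ge e^{2p(t_1-t)}$ for $t\le t_1$, contrary to (\ref{growth}). Thus $q\le\frac12$. The eigenvalues of $Q_-$ are symmetric about $0$, so the lemma follows.
\end{proof}

\begin{proposition}\label{positive}
Let $(U,Q)$ be a solution of (\ref{ode}) on $\R$ with $\Vert Q_-\Vert\le\frac12$. Then $\Vert Q(t)\Vert\le\frac12$ for all $t$, and $\re\chi(a,a)\ge0$ for every flat section $a$.
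\end{proposition}

\begin{proof}
By Theorem \ref{ctheorem}, $q_1$ is non-increasing and $q_n$ is non-decreasing. This gives the first assertion. In particular, the matrix $\cos\pi Q(t)$ is positive semidefinite for all $t$.

Let $Y(t)$ be the transport from $\theta=0$ to $\theta=\pi$ in (\ref{flat}). Variation of constants gives
\[
Y=e^{i\pi Q}+ie^{i\pi Q}\int_0^\pi e^{-i\theta Q}\left(e^{i\theta}U^\dagger-e^{-i\theta}U\right)e^{i\theta Q}\,d\theta+O(\vert U\vert^2).
\]
By Lemma \ref{model}, we may replace $Q,U$ by $Q_-,N$ in the second term, with error $O(t^{-2})$. Since $e^{-i\theta Q_-}Ne^{i\theta Q_-}=e^{i\theta}N$, the integral becomes $\pi(N^\dagger-N)$.

Now $N$ lowers the eigenvalues of $Q_-$ by $1$, and these lie in $[-\frac12,\frac12]$. So the image of $N$ lies in the $(-\frac12)$-eigenspace, and that of $N^\dagger$ in the $\frac12$-eigenspace. Thus $e^{i\pi Q_-}N=-iN$ and $e^{i\pi Q_-}N^\dagger=iN^\dagger$, and we obtain
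\[
Y=e^{i\pi Q}-\pi(U+U^\dagger)+O(t^{-2}).
\]

Put $x(t)=a(t,0)$, so that $\chi(a,a)=x^\dagger Yx$ and $\dot x=(U+U^\dagger)x$. Since $\cos\pi Q\ge0$, there is a constant $b>0$ such that, for $t\ll0$,
\[
\tfrac2\pi\re\chi(a,a)\ge-\tfrac{d}{dt}\vert x\vert^2-b\,t^{-2}\vert x\vert^2 .
\]
The left side is constant. If it were equal to $-\eps<0$, the non-negative function $e^{b/\vert t\vert}\vert x\vert^2$ would have derivative at least $\eps$ on a half-line $(-\infty,t_1]$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Clearly (i) implies (ii). By Lemma \ref{half}, Proposition \ref{positive} and (\ref{gram}), condition (ii) implies (iii). The same results show that (i) implies $c\le1$.

Assume (iii). By (F1) this condition does not depend on the base point, so it suffices to treat the ray through the base point. For $0\le\eps\le1$ put $S_\eps=I+\eps(S-I)$. Then $S_\eps+S_\eps^T$ is positive definite for $\eps<1$. By (F3) we have a continuous family of solutions of (\ref{ode}), all defined on $[t_0,\infty)$. Let $Z$ be the set of $\eps$ for which $t_-=-\infty$ and $\Vert Q_-\Vert<\frac12$. It contains $0$.

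First we show that $Z$ is open in $[0,1]$. Let $\eta>0$. Wherever $\Vert Q\Vert\le\frac12-\eta$, equation (\ref{ode}) gives
\begin{equation}\label{trap}
\tfrac{d}{dt}\vert U\vert^2\ge4\eta\vert U\vert^2,\qquad \Vert\dot Q\Vert\le2\vert U\vert^2 ,
\end{equation}
so $\Vert Q\Vert+\vert U\vert^2/(2\eta)$ is non-decreasing there. Suppose that this quantity is less than $\frac12-\eta$ at one time. Then it is so at all earlier times, whence $t_-=-\infty$ and $\Vert Q_-\Vert<\frac12$. For $\eps\in Z$ the supposition holds for some $\eta$, by Lemma \ref{model}. By continuity it then holds for nearby $\eps$.

Next, let $\eps$ lie in the closure of $Z$. By Proposition \ref{positive} and continuous dependence on initial data, $\Vert Q\Vert\le\frac12$ on the maximal interval. Hence $t_-=-\infty$ and $\Vert Q_-\Vert\le\frac12$. If equality holds, then $-1$ is an eigenvalue of $\mathcal M$ by Lemma \ref{model}. In that case $S_\eps+S_\eps^T$ is degenerate by (\ref{herm}), so $\eps=1$. It follows that $Z\supseteq[0,1)$, and that $t_-=-\infty$ for $\eps=1$ as well. This proves (i).

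Finally, for any $S$, the union of the rays contained in $M_S$ is closed. Indeed, on such rays $\vert U\vert^2\le me^{2t+2}+6\kappa$ by Lemma \ref{bounded}(b). By (F3) this bound passes to a limit ray, which therefore has no finite endpoint. If (ii) fails, this closed set has empty interior. On any other ray $t_-$ is finite, so $c$ is unbounded near $t_-$, and it tends to $\infty$ because it is monotone.
\end{proof}

\section{Related results and extensions}\label{comments}

\noindent{\em Tame functions}

Let $f$ be a cohomologically tame function on a smooth affine variety of dimension $d$. Sabbah proved that the Brieskorn lattice of $e^tf$ is pure and polarized for every $t$ (\cite{Sa08}), so we have a solution of (\ref{ode}) on $\R$. By \cite{Sa10} (see also \cite{Mo}), the eigenvalues of $Q$ tend to the spectrum at infinity $\alpha_1\ge\dots\ge\alpha_n$ as $t\to-\infty$. As $t\to+\infty$ they tend to the union $\beta_1\ge\dots\ge\beta_n$ of the spectra of the critical points. Here both spectra are centred at $0$, so that they lie in $[-\frac d2,\frac d2]$. Theorem \ref{ctheorem} now bounds the transcendental numbers $q_j$ by these algebraic ones.

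\begin{corollary}
For all $t$ and $k$,
\[
\beta_1+\dots+\beta_k\ \le\ q_1(t)+\dots+q_k(t)\ \le\ \alpha_1+\dots+\alpha_k .
\]
In particular $c\le d$ at every scale.
\end{corollary}

\medskip
\noindent{\em Projective spaces}

Up to the moves in (F1), the Stokes matrix of the quantum cohomology of $\C P^d$ is $S_{ij}=\binom{d+1}{j-i}$ (\cite{Guz}). The leading $2\times2$ minor of $S+S^T$ is $4-(d+1)^2$, so Theorem \ref{global} shows that $M_S=\calC$ only for $d=1$. Thus $\C P^1$, the example of \cite{DGR}, is the only projective space whose $tt^\ast$ structure is smooth for all couplings. For $d\ge2$ the rays of small quantum cohomology are smooth (\cite{Sa08}, \cite{Ir}), but each of them is a limit of singular rays.

If $S$ is any integer matrix satisfying (iii), then $\mathbb Z^n$ modulo the radical of $S+S^T$ is a positive definite lattice generated by vectors of square $2$. It is therefore a sum of ADE root lattices. Hence the positivity which underlies the ADE classification in \cite{CV93} is a consequence of global smoothness alone.

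\medskip
\noindent{\em Sharpness}

The individual eigenvalues of $Q$ need not be monotone. For $\C P^1$ they are $\pm q(t)$, where $q$ decreases strictly from $\frac12$ to $0$. Tensor products of solutions of (\ref{ode}) are solutions, so $\C P^1\times\C P^1$ gives a solution with eigenvalues $\pm q(t)\pm q(t+1)$. Its second eigenvalue $q(t)-q(t+1)$ is positive and tends to $0$ at both ends. This is why Theorem \ref{ctheorem} is stated for the partial sums.

Nor can $e^{2t}$ in Proposition \ref{convex} be replaced by $e^{pt}$ with $0<p<2$. Take $n=2$ and $S\ne I$ close to $I$. By Theorem \ref{global} and Lemma \ref{model}, $q=\Vert Q_-\Vert$ is small and positive, so we may assume that $p<2-4q$. By (\ref{trap}), $c=2q-O(e^{(2-4q)t})$ as $t\to-\infty$. As a function of $e^{pt}$, then, $c$ is strictly decreasing and has derivative $0$ at the origin, so it is not convex.

\begin{thebibliography}{99}

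\bibitem{CFIV} S. Cecotti, P. Fendley, K. Intriligator and C. Vafa, \emph{A new supersymmetric index}, Nuclear Phys. B 386 (1992), 405--452.

\bibitem{CV91} S. Cecotti and C. Vafa, \emph{Topological--anti-topological fusion}, Nuclear Phys. B 367 (1991), 359--461.

\bibitem{CVI} S. Cecotti and C. Vafa, \emph{Ising model and $N=2$ supersymmetric theories}, Comm. Math. Phys. 157 (1993), 139--178.

\bibitem{CV93} S. Cecotti and C. Vafa, \emph{On classification of $N=2$ supersymmetric theories}, Comm. Math. Phys. 158 (1993), 569--644.

\bibitem{DV} A. Dabholkar and C. Vafa, \emph{$tt^\ast$ geometry and closed string tachyon potential}, J. High Energy Phys. 02 (2002), 008.

\bibitem{DGR} J. F. Dorfmeister, M. A. Guest and W. Rossman, \emph{The $tt^\ast$ structure of the quantum cohomology of $\C P^1$ from the viewpoint of differential geometry}, Asian J. Math. 14 (2010); arXiv:0905.3876.

\bibitem{Du} B. Dubrovin, \emph{Geometry and integrability of topological-antitopological fusion}, Comm. Math. Phys. 152 (1993), 539--564.

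\bibitem{Gu} M. A. Guest, \emph{Gamma classes, central connection matrices, and $tt^\ast$ geometry}, arXiv:2611.11338.

\bibitem{GH} M. A. Guest and C. Hertling, \emph{Painlev\'e III: A Case Study in the Geometry of Meromorphic Connections}, Lecture Notes in Math. 2198, Springer, 2017.

\bibitem{GIL} M. A. Guest, A. R. Its and C.-S. Lin, \emph{Isomonodromy aspects of the $tt^\ast$ equations of Cecotti and Vafa II. Riemann--Hilbert problem}, Comm. Math. Phys. 336 (2015), 337--380.

\bibitem{Guz} D. Guzzetti, \emph{Stokes matrices and monodromy of the quantum cohomology of projective spaces}, Comm. Math. Phys. 207 (1999), 341--383.

\bibitem{Hen} P. Henrici, \emph{Bounds for iterates, inverses, spectral variation and fields of values of non-normal matrices}, Numer. Math. 4 (1962), 24--40.

\bibitem{He} C. Hertling, \emph{$tt^\ast$ geometry, Frobenius manifolds, their connections, and the construction for singularities}, J. Reine Angew. Math. 555 (2003), 77--161.

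\bibitem{HSa} C. Hertling and C. Sabbah, \emph{Examples of non-commutative Hodge structures}, J. Inst. Math. Jussieu 10 (2011), 635--674.

\bibitem{HSe} C. Hertling and C. Sevenheck, \emph{Nilpotent orbits of a generalization of Hodge structures}, J. Reine Angew. Math. 609 (2007), 23--80.

\bibitem{Ir} H. Iritani, \emph{$tt^\ast$-geometry in quantum cohomology}, arXiv:0906.1307.

\bibitem{MTW} B. M. McCoy, C. A. Tracy and T. T. Wu, \emph{Painlev\'e functions of the third kind}, J. Math. Phys. 18 (1977), 1058--1092.

\bibitem{Mo} T. Mochizuki, \emph{Asymptotic behaviour of variation of pure polarized TERP structure}, Publ. Res. Inst. Math. Sci. 47 (2011), 419--534.

\bibitem{Sa08} C. Sabbah, \emph{Fourier--Laplace transform of a variation of polarized complex Hodge structure}, J. Reine Angew. Math. 621 (2008), 123--158.

\bibitem{Sa10} C. Sabbah, \emph{Fourier--Laplace transform of a variation of polarized complex Hodge structure, II}, Adv. Stud. Pure Math. 59 (2010), 289--347.

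\bibitem{Sa11} C. Sabbah, \emph{Non-commutative Hodge structures}, Ann. Inst. Fourier 61 (2011); arXiv:1107.5890.

\bibitem{Si} C. T. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990), 713--770.

\bibitem{Za} A. B. Zamolodchikov, \emph{``Irreversibility'' of the flux of the renormalization group in a 2D field theory}, JETP Lett. 43 (1986), 730--732.

\end{thebibliography}

\end{document}
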